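\documentclass[reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amssymb}

\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}
\theoremstyle{remark}
\newtheorem*{rems*}{Remarks}

\newcommand{\TT}{\mathbb{T}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\PP}{\mathbb{P}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Homeo}{Homeo}
\DeclareMathOperator{\Diff}{Diff}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\re}{Re}

\begin{document}

\title{Random diffeomorphisms and rotation numbers --- the almost sure behavior}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $f$ be a randomly rotated circle diffeomorphism such that $\log f'$ is, up to a constant, a Gaussian Fourier series with regularly decreasing standard deviations $\sigma_n$. If
\[
\sum\sigma_n=\infty
\]
then with probability 1 the rotation number of $f$ is rational and $f$ is Morse--Smale. This covers the Malliavin--Shavgulidze measure.

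It follows that the maps without periodic points form a Haar null subset of $\Homeo_+(\TT)$ and of $\Diff^1_+(\TT)$. We also treat the Dubins--Freedman homeomorphism.
\end{abstract}
\maketitle

\section{Introduction}

This paper takes a heuristic from Kozma's work \cite{Koz05} on Fourier expansions after a random change of variable, and applies it to the iterates of a random map. It was proved there that a triple logarithmic modulus of continuity is the sharp condition for almost sure convergence at a point. The divergence half of that result rests on the fact that a random homeomorphism gets, at each of infinitely many scales, a small and fresh chance to line up with an oscillating pattern. The accompanying 0-1 laws come from fixing finitely many values of the homeomorphism and using the randomness left between them. In our proof, loose analogues of the pattern and the fixed values will be a nearly periodic orbit and the values along this orbit.

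In sections \ref{sec:density} and \ref{sec:locking} we ask whether a random diffeomorphism of the circle has a periodic point. The model is the following. Let $\sigma_0\geq\sigma_1\geq\dots>0$ satisfy $\inf\sigma_{2n}/\sigma_n>0$. Let $A_n,B_n$ be independent standard normal variables, and assume that
\[
Z(x)=\sigma_0A_0+\sum_{n\geq1}\sigma_n(A_n\cos2\pi nx+B_n\sin2\pi nx)
\]
is almost surely continuous. With $\theta$ uniform on $[0,1]$ and independent of $Z$, put
\begin{equation}\label{eq:model}
f(x)=\theta+\frac{\int_0^xe^{Z}}{\int_0^1e^{Z}}.
\end{equation}
Call a circle homeomorphism \emph{topologically Morse--Smale} if its set of periodic points is finite and non-empty and each of them is attracting or repelling. A $C^1$ diffeomorphism is \emph{Morse--Smale} if, in addition, no periodic orbit has multiplier $1$.

\begin{thm}\label{thm:main}
If $\sum\sigma_n=\infty$ then $f$ is Morse--Smale with probability $1$. More generally, for every fixed orientation preserving homeomorphism $g$ of the circle, $f\circ g$ is almost surely topologically Morse--Smale, and it is almost surely Morse--Smale if $g$ is a $C^1$ diffeomorphism.
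\end{thm}

For $\sigma_n=\sigma/(\sqrt2\pi n)$, $n\ge1$, the function $Z-Z(0)$ is $\sigma$ times a Brownian bridge. The law of $f$ is then the Malliavin--Shavgulidze measure \cite{Sh78,MM91}, the standard quasi-invariant substitute for a Haar measure on $\Diff^1_+(\TT)$. Triestino \cite{T14} studied the dynamics of such an $f$, following Kolmogorov's question of what is typical in the probabilistic sense. Whether irrational rotation numbers have probability zero was left undecided there, and we know of no later answer. Theorem \ref{thm:main} says that they do, for every $\sigma$.

The freedom to choose $g$ gives a statement that does not depend on a model. Following Christensen \cite{C72}, a subset of a Polish group is \emph{Haar null} if it lies in a Borel set all of whose two-sided translates are null for one Borel probability measure.

\begin{thm}\label{thm:haar}
Let $G$ be $\Homeo_+(\TT)$, $\Diff^1_+(\TT)$, or any Polish group continuously included in $\Homeo_+(\TT)$ that contains all diffeomorphisms whose derivative has modulus of continuity $o(\sqrt t)$. The elements of $G$ which are not topologically Morse--Smale form a Haar null set.

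In $\Homeo_+(\TT)$, the union of all Haar null conjugacy classes is Haar null.
\end{thm}

Darji, Elekes, Kalina, Kiss and Vidny\'anszky \cite{DEKKV} determined which conjugacy classes are Haar null, for both the interval and the circle, but obtained the last assertion for the interval only.

Let us compare with what is known for a fixed map $h$ and the family $h+\theta$. If $h$ is a $C^3$ diffeomorphism, then by Herman's theorem \cite{H77} the rotation number is irrational on a set of $\theta$ of positive measure. So theorem \ref{thm:main} fails when $\sigma_n$ decreases fast. Rationality for almost every parameter was proved by \'Swi\k{a}tek \cite{Sw88} for maps with a critical point, by Khanin and Vul \cite{KV91} for maps with a break, and by Ghazouani \cite{G18} for typical piecewise affine maps with two breaks. In these results the locking is caused by singular points, at which the orbit meets the same distortion at every scale. Our $f$ has no such point. It can even be of class $C^{3/2}$, and then its distortion at small scales is strong enough only for a sparse sequence of periods.

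The proof needs one deterministic fact (lemma \ref{lem:density}): for almost every $\theta$, if $h+\theta$ has no periodic point then it has an invariant density. The argument for it imitates Kotani theory \cite{Kot84,DS83,AK15}. The place of the Weyl function is taken by Arnold's complex rotation number \cite[\S27]{A83}, whose holomorphic dependence on the parameter is due to Risler \cite{R99}. Lemma \ref{lem:boundary} is a rough relative of the estimates of Buff and Goncharuk \cite{BG15} for analytic maps. For smooth diffeomorphisms, results related to the last two assertions of lemma \ref{lem:density} are in \cite{Ts92,Mat12}. The device of shifting a random field in two opposite directions (lemma \ref{lem:cost}) comes from proofs of the Mermin--Wagner theorem \cite{P81,MP15}.

In the last section we prove theorem \ref{thm:haar} and return to the Dubins--Freedman homeomorphism of \cite{Koz05}. For it the question was raised by Downarowicz, Mauldin and Warnock \cite{DMW92}.

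We close with a question that we have not answered. Does $\sum\sigma_n<\infty$ imply that the rotation number is irrational with positive probability? To first order, the interval of $\theta$ giving rotation number $r/q$ has length about $\sigma_q/q$, so we expect that it does.

\section{Preliminaries}

\subsection{Notations}
We write $\TT=\RR/\ZZ$. Functions and measures on $\TT$ are regarded as periodic objects on $\RR$, and $\|\cdot\|_2$ is the norm of $L^2(\TT)$. By a homeomorphism we mean an increasing homeomorphism $F$ of $\RR$ with $F(x+1)=F(x)+1$, or the circle map it induces. Its $n$th iterate is $F^n$. The letters $C$ and $c$ stand for positive constants that may change from line to line. In section \ref{sec:density} they are absolute unless stated otherwise.

\subsection{Random diffeomorphisms}
Our probability space is $\Omega=C(\TT)\times[0,1]$, with the uniform metric and with points $\omega=(Z,\theta)$. For real functions $u,v$ with cosine coefficients $u_n,v_n$ and sine coefficients $u_n',v_n'$ put
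\[
\langle u,v\rangle=\frac{u_0v_0}{\sigma_0^2}+\sum_{n\geq1}\frac{u_nv_n+u'_nv'_n}{\sigma_n^2},\qquad\|v\|_\sigma^2=\langle v,v\rangle .
\]
Fix an integer $m\ge1$ with $\sigma_{2n}\geq2^{-m}\sigma_n$ for all $n$. Then
\begin{equation}\label{eq:doubling}
\sigma_n^{-1}\leq2^m(1+n/N)^m\,\sigma_N^{-1}\qquad(n\geq0,\ N\geq1).
\end{equation}
So for smooth $v$ the product $\langle Z,v\rangle$ is defined for every continuous $Z$. It is a centered normal variable of variance $\|v\|_\sigma^2$. If $V$ is a finite dimensional space of smooth functions, the orthogonal projection $Z_V$ of $Z$ on $V$ has density proportional to $\exp(-\frac12\|v\|_\sigma^2)$, and it is independent of $Z-Z_V$.

Fix a smooth $\chi\not\equiv0$, supported in $(0,1)$, with $0\leq\chi\leq1$. For $0\leq j<N$ we call $I_{N,j}=[j/N,(j+1)/N)$ a \emph{cell}, and denote by $\chi_{N,j}$ the periodic extension of $\chi(Nx-j)$.

\begin{lem}\label{lem:norm}
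For all real $a_j$,
\[
\Big\|\sum_ja_j\chi_{N,j}\Big\|_\sigma^2\leq\frac{C}{N\sigma_N^2}\sum_ja_j^2,
\]
where $C$ depends only on $m$ and $\chi$.
\end{lem}

\begin{proof}
By \eqref{eq:doubling} and Parseval's identity,
$\|v\|_\sigma^2\leq C\sigma_N^{-2}(\|v\|_2^2+N^{-2m}\|v^{(m)}\|_2^2)$.
The functions $\chi_{N,j}$ have disjoint supports.
\end{proof}

\subsection{And rotation numbers}
We use the following classical facts \cite[chapter 11]{KH95}. The rotation number $\rho(F)=\lim F^n(x)/n$ is continuous, monotone in $F$ and invariant under conjugation. It is rational exactly when there is a periodic point. If $F^q(x)\geq x+r$ for one $x$ then $\rho(F)\geq r/q$, and likewise with $\leq$. A topologically Morse--Smale map is determined up to conjugacy by its rotation number and its number of periodic points. Hence these maps form countably many conjugacy classes, and a Borel set.

If $\rho(F)\notin\QQ$ then $F$ has a unique invariant probability measure $\mu_F$ on $\TT$. It has no atoms, and by uniqueness it depends weakly continuously on $F$. Its primitive $\psi_F$, normalized by $\psi_F(0)=0$, satisfies
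\begin{equation}\label{eq:semi}
\psi_F(x+1)=\psi_F(x)+1,\qquad\psi_F\circ F=\psi_F+\rho(F).
\end{equation}
If $\tilde F$ is a second map with irrational rotation number then
\begin{equation}\label{eq:difference}
\rho(\tilde F)-\rho(F)=\int_\TT\big(\psi_F(z)-\psi_F(F\tilde F^{-1}z)\big)\,d\mu_{\tilde F}(z).
\end{equation}
Indeed, $\psi_F(F\tilde F^{-1}z)=\psi_F(\tilde F^{-1}z)+\rho(F)$. Since $\psi_F(z)-z$ is periodic, the integral of $\psi_F(z)-\psi_F(\tilde F^{-1}z)$ equals that of $z-\tilde F^{-1}z$, which is $\rho(\tilde F)$.

The rational case is dealt with by a routine argument (compare \cite{T14,DEKKV}).

\begin{lem}\label{lem:rational}
Let $h$ be a homeomorphism. For almost every $\theta$ with $\rho(h+\theta)\in\QQ$, the map $h+\theta$ is topologically Morse--Smale. If $h$ is a $C^1$ diffeomorphism, then for almost every such $\theta$ it is Morse--Smale.
\end{lem}

\begin{proof}
Fix a reduced fraction $r/q$. For each $x$ there is a unique $\Theta(x)$ with $(h+\Theta(x))^q(x)=x+r$. The function $\Theta$ is continuous and periodic, and $(h+\theta)^q(x)-x-r$ has the sign of $\theta-\Theta(x)$.

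The function $x\mapsto h(x)+\Theta(x)$ is increasing. For suppose $x<x'$ and $h(x)+\Theta(x)\geq h(x')+\Theta(x')$. Then $\Theta(x)>\Theta(x')$, and after $q-1$ more steps we get $x+r\geq x'+r$, which is false.

So $\Theta$ has bounded variation. By Banach's indicatrix theorem it takes almost every value finitely many times per period. It has only countably many strict local extrema. Hence for almost every $\theta$ the function $\theta-\Theta$ has finitely many zeros on $\TT$ and changes sign at each. This is the first claim. If $h$ is $C^1$ then so is $\Theta$, and $\Theta'(x)=0$ exactly when the multiplier at $x$ is $1$. The second claim now follows from Sard's theorem.
\end{proof}

\section{The invariant density}\label{sec:density}

In this section nothing is random. Fix a homeomorphism $h$, write $\rho(\theta)=\rho(h+\theta)$, and let $E=\{\theta:\rho(\theta)\notin\QQ\}$.

\begin{lem}\label{lem:density}
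For almost every $\theta\in E$ the measure $\mu_{h+\theta}$ has a density $p\in L^2(\TT)$. Moreover $1\leq\|p\|_2^2\leq\rho'(\theta)$, and $E\cap\rho^{-1}(X)$ is null for every null set $X\subset\RR$.
\end{lem}

Shifting $\theta$, we may assume $h(0)=0$, so that $|h(x)-x|<1$. For $0<\delta\leq\frac18$ define
\[
h_\delta(x)=\frac{1-\delta}{\delta}\int_0^\delta h(x+s)\,ds+\delta x .
\]
This is a $C^1$ diffeomorphism, $h_\delta\to h$ uniformly as $\delta\to0$, and
\[
\delta\leq h_\delta'\leq\delta^{-1},\qquad h(x)-\delta\leq h_\delta(x)\leq h(x+\delta)+\delta .
\]
The map $h(x+\delta)+\delta+\theta$ is conjugate to $h+\theta+2\delta$ by a translation. Therefore
\begin{equation}\label{eq:sandwich}
\rho(\theta-\delta)\leq\rho(h_\delta+\theta)\leq\rho(\theta+2\delta).
\end{equation}

We begin by recalling the construction of the complex rotation number.

\begin{lem}\label{lem:torus}
There is a holomorphic map $\tau_\delta$ of the upper half plane into itself with the following property. For every $\zeta=\theta+iy$, $y>0$, there is a function $w$, continuous on $\{0\leq\im z\leq y\}$ and holomorphic inside, such that
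\[
w(z+1)=w(z)+1,\qquad w(h_\delta(x)+\zeta)=w(x)+\tau_\delta(\zeta)\quad(x\in\RR),
\]
\[
\iint_{[0,1]\times(0,y)}|w'|^2=\im\tau_\delta(\zeta).
\]
\end{lem}

\begin{proof}
The map $\Phi(x+it)=(1-t)x+t(h_\delta(x)+\zeta)$ is a diffeomorphism of $\{0\leq t\leq1\}$ onto our strip. Its Beltrami coefficient is $(\Phi_x+i\Phi_t)/(\Phi_x-i\Phi_t)$, where $\Phi_x=1-t+th'_\delta(x)>0$ and $\Phi_t=h_\delta(x)-x+\zeta$. This coefficient has supremum norm less than $1$ and is holomorphic in $\zeta$. Extend it to the plane with periods $1$ and $i$.

By the Ahlfors--Bers theorem \cite{AB60} there is a unique quasiconformal homeomorphism $W$ of the plane with this coefficient fixing $0$ and $1$, and $W(i)$ is holomorphic in $\zeta$. Put $\tau_\delta(\zeta)=W(i)$. The map $W$ conjugates the translations by $1$ and $i$ to conformal automorphisms without fixed points, that is, to translations. So $W(z+1)=W(z)+1$ and $W(z+i)=W(z)+\tau_\delta(\zeta)$. Since $W$ preserves orientation, $\im\tau_\delta(\zeta)>0$.

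Take $w=W\circ\Phi^{-1}$. It maps a period of the strip injectively onto a fundamental domain of $\ZZ+\tau_\delta(\zeta)\ZZ$, whose area is $\im\tau_\delta(\zeta)$.
\end{proof}

For $\delta\leq y\leq\frac18$ we use the notation
\[
F=h_\delta+\theta,\quad\tau=\tau_\delta(\theta+iy),\quad\Psi(x)=w(x+\tfrac12iy),\quad
D(x)^2=\iint_{[x-2y,x+2y]\times(0,y)}|w'|^2 .
\]
Note that $\Psi(x+1)=\Psi(x)+1$ and $D(x)^2\leq\im\tau$.

\begin{lem}\label{lem:trace}
For all $x$,
\begin{gather}
|\Psi(x')-\Psi(x)|\leq CD(x)\qquad\text{if }|x'-x|\leq y,\label{eq:near}\\
|\Psi(F(x))-\Psi(x)-\tau|\leq C\big(D(x)+D(F(x))\big)\log\tfrac1\delta,\label{eq:step}\\
\int_0^1|\Psi'|^2\leq\frac{\im\tau}{y}.\label{eq:energy}
\end{gather}
\end{lem}

\begin{proof}
The mean value inequality on discs gives
\[
|w'(u+iv)|\leq\frac{D(x)}{\min(v,y-v)}\qquad(|u-x|\leq y,\ 0<v<y).
\]
Taking $v=y/2$ we get \eqref{eq:near}. Integrating in $v$ we get, for the same $u$,
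\[
|w(u+i\delta^3)-\Psi(x)|\leq CD(x)\log\tfrac1\delta .
\]
Let $\nu$ be a probability measure on $[x,x+\delta]$ with density at most $\delta^{-3}$. By the Cauchy--Schwarz inequality,
\[
\int\!\!\int_0^{\delta^3}|w'(u+iv)|\,dv\,d\nu(u)\leq\big(\delta^3\cdot\delta^{-3}D(x)^2\big)^{1/2}=D(x).
\]
Hence $|\int w(u)\,d\nu(u)-\Psi(x)|\leq CD(x)\log\frac1\delta$. By symmetry the same holds with $w(u+iy)$ in place of $w(u)$.

Now let $\nu$ be uniform on $[x,x+\delta^2]$. Its image under $F$ lives on $[F(x),F(x)+\delta]$ and has density at most $\delta^{-3}$. Integrating the identity $w(F(u)+iy)=w(u)+\tau$ against $\nu$ gives \eqref{eq:step}.

Finally, write $w'(z)=\sum c_ne^{2\pi inz}$. The function $\int_0^1|w'(u+iv)|^2du=\sum|c_n|^2e^{-4\pi nv}$ is convex in $v$. So its value at $y/2$ is at most its mean over $(0,y)$. This is \eqref{eq:energy}.
\end{proof}

\begin{lem}\label{lem:boundary}
Suppose that on $[\theta-3\delta,\theta+3\delta]$ the function $\rho$ takes no value $r/q$ with $1\le q\leq\delta^{-1/3}$. Then
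\[
|\tau_\delta(\theta+i\delta)-\rho(\theta)|\leq C\delta^{1/3}\log^2\tfrac1\delta .
\]
In any unit interval, the $\theta\in E$ that violate the assumption have measure at most $C\delta^{1/3}$.
\end{lem}

\begin{proof}
Take $y=\delta$ and $x_j=F^j(0)$. Let $l$ be the least index such that $|x_l-x_k-r|\leq\delta$ for some $k<l$ and $r\in\ZZ$, and put $q=l-k$. Then
\[
(F-\delta)^q(x_k)\leq x_k+r\leq(F+\delta)^q(x_k),
\]
so \eqref{eq:sandwich} gives $\rho(\theta-2\delta)\leq r/q\leq\rho(\theta+3\delta)$. By the assumption, $q>\delta^{-1/3}$. Also by the assumption, the range of $\rho$ on $[\theta-3\delta,\theta+3\delta]$ has length at most $2\delta^{1/3}$. Hence $|r/q-\rho(\theta)|\leq2\delta^{1/3}$.

The points $x_k,\dots,x_{l-1}$ are $\delta$-separated modulo $1$, so $\sum_{j=k}^lD(x_j)^2\leq C\im\tau$. Sum \eqref{eq:step} over these points and apply \eqref{eq:near} to $x_k$ and $x_l-r$. We obtain
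\[
|q\tau-r|\leq C\log\tfrac1\delta\sum_{j=k}^lD(x_j)\leq C\log\tfrac1\delta\,(q\im\tau)^{1/2}\leq C\log\tfrac1\delta\,|q\tau-r|^{1/2}.
\]
Thus $|\tau-r/q|\leq Cq^{-1}\log^2\frac1\delta$, and the estimate follows.

A point of $E$ that violates the assumption lies within $3\delta$ of one of the intervals $\rho^{-1}(r/q)$ with $q\leq\delta^{-1/3}$, but not in it. Each such interval accounts for measure at most $6\delta$, and at most $C\delta^{-2/3}$ of them are relevant to a unit interval.
\end{proof}

\begin{proof}[Proof of lemma \ref{lem:density}]
Almost every $\theta\in E$ is a density point of $E$ at which the monotone function $\rho$ has a finite derivative $\lambda\geq0$. Fix such a $\theta$. For small $\epsilon>0$ put $\delta=\epsilon^4$ and
\[
G_\epsilon(z)=\frac{\tau_\delta(\theta+\epsilon z+i\delta)-\rho(\theta)}{\epsilon}.
\]
This function is holomorphic near the closed upper half plane and has positive imaginary part. Since $\delta^{1/3}\log^2\frac1\delta=o(\epsilon)$, lemma \ref{lem:boundary} and the choice of $\theta$ show that $G_\epsilon(s)\to\lambda s$ in measure on every bounded real interval. The function
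\[
U_\epsilon=\im\frac{-1}{G_\epsilon+i}=\frac{1+\im G_\epsilon}{|G_\epsilon+i|^2}
\]
is harmonic, and $0<U_\epsilon\leq(1+\im G_\epsilon)^{-1}\leq1$. By the Poisson formula,
\[
U_\epsilon(i)\to\frac1\pi\int_\RR\frac{ds}{(1+\lambda^2s^2)(1+s^2)}=\frac1{1+\lambda}.
\]
Hence $\limsup\im G_\epsilon(i)\leq\lambda$. In other words, for $y=\epsilon+\delta$ we have $\im\tau\leq(\lambda+o(1))\epsilon$.

Apply lemma \ref{lem:trace} with this $y$ and put $\psi_\epsilon=\re(\Psi-\Psi(0))$. Then $\|\psi_\epsilon'\|_2^2\leq\lambda+o(1)$ and
\[
\sup_x\big|\psi_\epsilon(h_\delta(x)+\theta)-\psi_\epsilon(x)-\re\tau\big|=O\big(\sqrt\epsilon\log\tfrac1\epsilon\big)\to0 .
\]
Along a subsequence, $\psi_\epsilon$ converges uniformly to an absolutely continuous function $\psi$. It satisfies $\psi(x+1)=\psi(x)+1$ and $\|\psi'\|_2^2\leq\lambda$, and $\psi\circ(h+\theta)-\psi$ is constant.

So $\psi'\,dx$ is an invariant signed measure of total mass $1$. Its positive and negative parts are invariant too, hence are multiples of $\mu_{h+\theta}$. Therefore $\mu_{h+\theta}=\psi'\,dx$, and $p=\psi'$ is the required density.

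Clearly $\|p\|_2\geq\int p=1$. Thus $\rho'\geq1$ almost everywhere on $E$. For a Borel set $X$, the measure of $E\cap\rho^{-1}(X)$ is then at most $\int_{\rho^{-1}(X)}\rho'$, which is at most the measure of $X$.
\end{proof}

\section{Mode locking}\label{sec:locking}

This section contains the proof of theorem \ref{thm:main}. Fix $g$ and write $F=f\circ g$.

Here is the idea. Suppose that $\rho(F)$ is irrational and differs from $r/q$ by much less than $\sigma_q/q$. Since $\sum\sigma_q=\infty$, this should happen for infinitely many $q$. Freeze $f$ along an orbit of length $q$. This keeps the rotation number near $r/q$. The frequencies of $Z$ comparable to $q$ can still raise $f$ by about $\sigma_q/q$ between the frozen points, at a bounded cost in probability. If the raised map also had an invariant density, its rotation number would grow by about $\sigma_q/q$, which is too much. Three things are needed to make this a proof.
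\begin{enumerate}
\item A set of maps on which the invariant densities are controlled uniformly (lemma \ref{lem:K}).
\item A bound for the cost of a perturbation whose location and scale depend on the map being perturbed (lemmas \ref{lem:surgery} and \ref{lem:cost}).
\item A lower bound for its effect on the rotation number (lemma \ref{lem:gain}).
\end{enumerate}

Put $s_q=\min(\sigma_q,1/q)$. This sequence is non-increasing, and $\sum s_q=\infty$ by Cauchy's condensation test. By Khinchin's theorem \cite[chapter VII]{Ca57}, it follows that
\begin{equation}\label{eq:khinchin}
\liminf_{q\to\infty}\frac{\dist(q\alpha,\ZZ)}{s_q}=0\qquad\text{for almost every }\alpha .
\end{equation}

\begin{lem}\label{lem:K}
Assume $\PP(\rho(F)\notin\QQ)>0$. Then there are $x_0\in\RR$, $M\geq1$ and a compact set $K\subset\Omega$ with $\PP(K)>0$ on which the following hold.
\begin{enumerate}
\item[(a)] $\rho(F)$ is irrational and satisfies \eqref{eq:khinchin}.
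\item[(b)] $\mu_F$ has a density $p$ with $\|p\|_2\leq M$, and $\omega\mapsto p$ is continuous from $K$ to $L^2(\TT)$.
\item[(c)] $M^{-1}|x-x_0|\leq|\psi_F(x)-\psi_F(x_0)|\leq M|x-x_0|$ for all $x\in\RR$.
\item[(d)] $\|Z\|_\infty\leq M$, and $|\langle Z,\chi_{N,j}\rangle|\leq MN^{1/4}\|\chi_{N,j}\|_\sigma$ for all $N$ and $j$.
\end{enumerate}
\end{lem}

\begin{proof}
For fixed $Z$ the map $F$ has the form $h+\theta$. By lemma \ref{lem:density} and Fubini's theorem, almost surely on the event $\rho(F)\notin\QQ$ there is a density $p\in L^2$ and (a) holds. The map $\omega\mapsto p$ is Borel, because the Fourier coefficients of $p$ are continuous in $\omega$.

For each such $\omega$, the derivative $\psi_F'(x)$ exists and lies in $(0,\infty)$ on a set of $x$ of positive measure. By Fubini's theorem again, there is an $x_0$ at which this happens with positive probability. Since $\psi_F$ is monotone and $\psi_F(x)-x$ is bounded, it implies (c) for some $M$ depending on $\omega$. By the Borel--Cantelli lemma, (d) also holds almost surely for some $M$.

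Fix an $M$ that works on an event of positive probability. Lusin's theorem provides $K$ inside this event.
\end{proof}

Assume that we are in the situation of lemma \ref{lem:K}, and set
\[
\eta=\frac{e^{-M}}{5M},\qquad L=\lceil96M^2e^{2M}\rceil .
\]
Let $Q$ be a large integer. From now on constants may depend on $M$, $\chi$ and the sequence $(\sigma_n)$, but not on $Q$ or $\omega$.

For $\omega\in\Omega$ put $x_k=F^k(x_0)$. Let $q=q(\omega)$ be the least integer $q\geq Q$, if there is one, such that
\begin{equation}\label{eq:return}
\dist(x_q-x_0,\ZZ)\leq\eta s_q .
\end{equation}
By \eqref{eq:semi}, $\psi_F(x_q-r)-\psi_F(x_0)=q\rho(F)-r$ for all integers $q\ge1$ and $r$. So (a) and (c) show that $q(\omega)$ exists for every $\omega\in K$. If $r$ is the integer nearest to $x_q-x_0$, then (c) also gives
\begin{equation}\label{eq:close}
\Big|\rho(F)-\frac rq\Big|\leq M\eta\beta\quad\text{on }K,\qquad\text{where }\beta=\frac{s_q}{q}.
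\end{equation}

Put $N=Lq$, and abbreviate $I_j=I_{N,j}$ and $\chi_j=\chi_{N,j}$. Let $\Gamma=\Gamma(\omega)$ be the set of cells containing, modulo $1$, one of the points $0,g(x_0),\dots,g(x_{q-1})$. The other cells form at most $q+1$ maximal runs of consecutive cells. In each run of length at least two, declare the first and the last cell \emph{active}, with signs $\kappa_j=1$ and $\kappa_j=-1$ respectively. There are at most $4q$ active cells.

For $\omega\in K$ and an active cell $I_j$ define
\[
m_j(a)=\int_{I_j}e^{Z+a\chi_j}.
\]
This function is strictly increasing, and
\begin{equation}\label{eq:mass}
\frac cN\leq m_j'(a)\leq\frac CN,\qquad0\leq m_j''(a)\leq m_j'(a)\qquad(|a|\leq1).
\end{equation}
We have $N\beta=Ls_q\leq L/Q$. So for large $Q$ there are unique numbers $a_j^\pm$ with
\[
m_j(a_j^\pm)=m_j(0)\pm\kappa_j\beta .
\]
Since $m_j(a_j^+)+m_j(a_j^-)=2m_j(0)$, Taylor's formula and \eqref{eq:mass} give
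\begin{equation}\label{eq:a}
|a_j^\pm|\leq Cs_q,\qquad|a_j^++a_j^-|\leq Cs_q^2 .
\end{equation}
Define two maps $T^\pm:K\to\Omega$ by
\[
T^\pm(Z,\theta)=(Z+\xi^\pm,\theta),\qquad\xi^\pm=\sum_{I_j\text{ active}}a_j^\pm\chi_j .
\]

\begin{lem}\label{lem:surgery}
The maps $T^\pm$ move points by at most $C/Q$, preserve $x_0,\dots,x_q$ as well as $q$ and $\Gamma$, and are injective. If $\tilde f$ is the diffeomorphism corresponding to $T^+\omega$ and $b=\beta/\int_0^1e^Z$, then $\tilde f\geq f$ everywhere, and $\tilde f=f+b$ outside a subset of $\TT$ of measure at most $6/L$.
\end{lem}

\begin{proof}
The first claim follows from \eqref{eq:a}. In each run, $T^+$ adds $\beta$ to the integral of $e^Z$ over the first cell and takes $\beta$ from the integral over the last. On each active cell the change of $e^Z$ has constant sign. So $\int_0^1e^Z$ does not change. The integral $\int_0^xe^Z$ is unchanged when $x$ is in a cell of $\Gamma$, grows by $\beta$ when $x$ is in an inner cell of a run, and grows by an amount in $[0,\beta]$ otherwise. All but at most $3(q+1)\leq6q$ of the $Lq$ cells are inner. This proves the claims about $\tilde f$.

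For $T^-$ the signs are reversed. In both cases $f$ is unchanged at $g(x_0),\dots,g(x_{q-1})$. Hence $x_1,\dots,x_q$ are unchanged, and with them $q$ and $\Gamma$.

Suppose $T^+\omega=T^+\omega'$. Then $\omega$ and $\omega'$ have the same $\theta$, $q$ and $\Gamma$. The difference $Z-Z'$ is a combination of the $\chi_j$ over the active cells, and $e^Z$ and $e^{Z'}$ have equal integrals over each such cell. As $m_j$ is strictly increasing, $Z=Z'$. The same argument applies to $T^-$.
\end{proof}

\begin{lem}\label{lem:cost}
For every Borel set $A\subset K$ we have $\PP(A)\leq C\sqrt{\PP(T^+A)}$.
\end{lem}

\begin{proof}
First restrict to the part of $K$ where $(q,\Gamma)$ takes a given value. Let $V$ be the span of the $\chi_j$ over the active cells, write $Z_V=\sum u_j\chi_j$, and condition on $Z-Z_V$ and $\theta$. Then $T^\pm$ acts on each coordinate $u_j$ separately, by adding a constant to the integral of $e^Z$ over $I_j$. This integral is a smooth increasing function of $u_j$, so the derivative of the action on $u_j$ is $m_j'(0)/m_j'(a_j^\pm)$. The finite dimensional change of variables formula gives
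\begin{equation}\label{eq:jacobian}
\PP(T^\pm A)=\int_AJ^\pm\,d\PP,\qquad
J^\pm=\exp\Big(-\langle Z,\xi^\pm\rangle-\tfrac12\|\xi^\pm\|_\sigma^2\Big)\prod_j\frac{m_j'(0)}{m_j'(a_j^\pm)} .
\end{equation}
There are countably many values of $(q,\Gamma)$, and by lemma \ref{lem:surgery} the corresponding parts of $K$ have disjoint images. So \eqref{eq:jacobian} holds for all Borel $A\subset K$.

We now bound $J^+J^-$ from below. Recall that $qs_q\leq1$, and that $s_q\leq\sigma_q\leq C\sigma_N$ by \eqref{eq:doubling}. By \eqref{eq:mass} and \eqref{eq:a}, the product in $J^\pm$ is at least $\exp(-\sum_j|a_j^\pm|)\geq\exp(-Cqs_q)\geq c$. By lemma \ref{lem:norm},
\[
\|\xi^\pm\|_\sigma^2\leq\frac{Cqs_q^2}{N\sigma_N^2}\leq C .
\]
The linear terms nearly cancel. Indeed, by (d), lemma \ref{lem:norm} and \eqref{eq:a},
\[
|\langle Z,\xi^++\xi^-\rangle|\leq Cqs_q^2\cdot N^{1/4}\cdot\frac1{\sqrt N\sigma_N}\leq Cqs_qN^{-1/4}\leq C .
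\]
Thus $J^+J^-\geq c$ on $K$. By the Cauchy--Schwarz inequality,
\[
\PP(A)\leq C\int_A\sqrt{J^+J^-}\,d\PP\leq C\sqrt{\PP(T^+A)\,\PP(T^-A)}\leq C\sqrt{\PP(T^+A)}.\qedhere
\]
\end{proof}

\begin{lem}\label{lem:gain}
If $Q$ is large enough then $T^+K$ is disjoint from $K$.
\end{lem}

\begin{proof}
Suppose that $\omega$ and $T^+\omega$ both lie in $K$. Mark the objects belonging to $T^+\omega$ with a tilde. The two points have the same $q$ and $r$, so \eqref{eq:close} gives
\begin{equation}\label{eq:upper}
|\rho(\tilde F)-\rho(F)|\leq2M\eta\beta=\tfrac25e^{-M}\beta\leq\tfrac25b .
\end{equation}

On the other hand $F\tilde F^{-1}=f\tilde f^{-1}$, and $\tilde f'\leq e^{2M}$ by (d). So lemma \ref{lem:surgery} shows that $F\tilde F^{-1}z\leq z$ for all $z$, and that $F\tilde F^{-1}z=z-b$ on a set $Y\subset\TT$ whose complement has measure at most $6e^{2M}/L\leq1/(16M^2)$. By \eqref{eq:difference},
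\[
\rho(\tilde F)-\rho(F)\geq b\int_Yp_b\,\tilde p,\qquad\text{where }p_b(z)=\frac1b\int_{z-b}^zp .
\]
By (b), the densities form a compact subset of $L^2$ and depend uniformly continuously on $\omega\in K$. Also $b\leq e^M/Q^2$, and $T^+$ moves points by at most $C/Q$. Hence $\|p_b-p\|_2$ and $\|\tilde p-p\|_2$ tend to $0$ as $Q\to\infty$, uniformly in $\omega$.

The Cauchy--Schwarz inequality gives $\int_Yp\geq1-M\cdot\frac1{4M}=\frac34$, and then $\int_Yp^2\geq\frac9{16}$. So for large $Q$ we get $\rho(\tilde F)-\rho(F)\geq\frac12b$. This contradicts \eqref{eq:upper}.
\end{proof}

\begin{proof}[Proof of theorem \ref{thm:main}]
Assume that $\rho(F)$ is irrational with positive probability, and take $K$ from lemma \ref{lem:K}. By lemmas \ref{lem:surgery}, \ref{lem:cost} and \ref{lem:gain}, for all large $Q$,
\[
\PP(K)^2\leq C\,\PP(T^+K)\leq C\,\PP\{\omega:0<\dist(\omega,K)\leq C/Q\}.
\]
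The sets on the right decrease to the empty set as $Q\to\infty$. So $\PP(K)=0$, a contradiction. Hence $\rho(F)$ is almost surely rational. Lemma \ref{lem:rational}, applied for each fixed $Z$, completes the proof.
\end{proof}

\begin{rems*}
1. The conclusion passes to every measure absolutely continuous with respect to the law of $f$. This includes the unquotiented measure of the Schwarzian field theory \cite{BLW}.

2. The theorem reaches well past Brownian regularity. For $\sigma_n=1/(n\log n)$, $n\geq2$, we have $\sum n\sigma_n^2<\infty$. So $\log f'$ lies almost surely in the Sobolev space $H^{1/2}$, to which a Brownian bridge does not belong. One may divide further by $\log\log n$, $\log\log\log n$ and so on.
\end{rems*}

\section{Haar null sets and the Dubins--Freedman model}

\begin{proof}[Proof of theorem \ref{thm:haar}]
Take $\sigma_n=1/((n+2)\log(n+2))$. By the Salem--Zygmund estimate \cite[chapter 6]{Ka85}, the part of $Z$ with frequencies in $[2^k,2^{k+1})$ almost surely has supremum $O(2^{-k/2}k^{-1/2})$. By Bernstein's inequality, $Z$ and hence $f'$ have modulus of continuity $o(\sqrt t)$. So $f\in G$ almost surely. By the Lusin--Souslin theorem, $G$ is a Borel subset of $\Homeo_+(\TT)$ and inherits its Borel sets from it. Thus the law of $f$ is a Borel probability measure on $G$.

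Let $X$ be the set of elements of $G$ that are not topologically Morse--Smale. It is Borel and invariant under conjugation. So for $g_1,g_2\in G$ we have $f\in g_1Xg_2$ if and only if $f\circ g_2^{-1}\circ g_1^{-1}\in X$. By theorem \ref{thm:main} this event has probability $0$, and $X$ is Haar null.

For $G=\Homeo_+(\TT)$, the complement of $X$ consists of countably many conjugacy classes. A countable union of Haar null sets is Haar null, and the last assertion follows.
\end{proof}

Finally, let $\varphi$ be the Dubins--Freedman homeomorphism \cite{DF67} used in \cite{Koz05}. It fixes $0$ and $1$, and its value at the midpoint of each dyadic interval is chosen uniformly between its values at the endpoints, using independent uniform variables. Downarowicz, Mauldin and Warnock \cite{DMW92} showed that for a randomly rotated $\varphi$ each rational rotation number has positive probability. They left open whether these probabilities add up to $1$. Here no perturbation is needed, because the independence of the scales rules out an invariant density directly.

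\begin{thm}
If $\theta$ is uniform and independent of $\varphi$, then $\varphi+\theta$ is topologically Morse--Smale with probability $1$.
\end{thm}

\begin{proof}
Fix $x$. The slope of $\varphi$ over the dyadic interval of length $2^{-n}$ containing $x$ is $\prod_{k\leq n}2U_k$, where the $U_k$ are independent and uniform on $[0,1]$. The expectation of $\log2U_k$ is $\log2-1<0$, so the slope tends to $0$ almost surely. By Fubini's theorem, almost surely $\varphi'=0$ almost everywhere.

Suppose that $F=\varphi+\theta$ has an irrational rotation number and an invariant density. For $\mu_F$-almost every $x$, the function $\psi_F$ has a positive finite derivative at both $x$ and $F(x)$. Then \eqref{eq:semi} gives $F'(x)=\psi_F'(x)/\psi_F'(F(x))>0$. This holds on a set of positive Lebesgue measure, which is impossible when $\varphi'=0$ almost everywhere. The theorem now follows from lemmas \ref{lem:density} and \ref{lem:rational}.
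\end{proof}

\begin{thebibliography}{DEKKV}

\bibitem[AB60]{AB60} L. Ahlfors and L. Bers, \emph{Riemann's mapping theorem for variable metrics}, Ann. of Math. 72 (1960), 385--404.

\bibitem[A83]{A83} V. I. Arnold, \emph{Geometrical methods in the theory of ordinary differential equations}, Springer, 1983.

\bibitem[AK15]{AK15} A. Avila and R. Krikorian, \emph{Monotonic cocycles}, Invent. Math. 202 (2015), 271--331.

\bibitem[BLW]{BLW} R. Bauerschmidt, I. Losev and P. Wildemann, \emph{Probabilistic definition of the Schwarzian field theory}, arXiv:2406.17068.

\bibitem[BG15]{BG15} X. Buff and N. Goncharuk, \emph{Complex rotation numbers}, J. Mod. Dyn. 9 (2015), 169--190.

\bibitem[Ca57]{Ca57} J. W. S. Cassels, \emph{An introduction to Diophantine approximation}, Cambridge University Press, 1957.

\bibitem[C72]{C72} J. P. R. Christensen, \emph{On sets of Haar measure zero in abelian Polish groups}, Israel J. Math. 13 (1972), 255--260.

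\bibitem[DEKKV]{DEKKV} U. B. Darji, M. Elekes, K. Kalina, V. Kiss and Z. Vidny\'anszky, \emph{The structure of random homeomorphisms}, arXiv:1705.01884.

\bibitem[DS83]{DS83} P. Deift and B. Simon, \emph{Almost periodic Schr\"odinger operators III}, Comm. Math. Phys. 90 (1983), 389--411.

\bibitem[DMW92]{DMW92} T. Downarowicz, R. D. Mauldin and T. T. Warnock, \emph{Random circle homeomorphisms}, Ergodic Theory Dynam. Systems 12 (1992), 441--458.

\bibitem[DF67]{DF67} L. E. Dubins and D. A. Freedman, \emph{Random distribution functions}, Proc. Fifth Berkeley Symposium, vol. II, part 1 (1967), 183--214.

\bibitem[G18]{G18} S. Ghazouani, \emph{Teichm\"uller dynamics, dilation tori and piecewise affine circle homeomorphisms}, arXiv:1803.10129.

\bibitem[H77]{H77} M. R. Herman, \emph{Mesure de Lebesgue et nombre de rotation}, Lecture Notes in Math. 597, Springer, 1977, 271--293.

\bibitem[Ka85]{Ka85} J.-P. Kahane, \emph{Some random series of functions}, 2nd ed., Cambridge University Press, 1985.

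\bibitem[KH95]{KH95} A. Katok and B. Hasselblatt, \emph{Introduction to the modern theory of dynamical systems}, Cambridge University Press, 1995.

\bibitem[KV91]{KV91} K. M. Khanin and E. B. Vul, \emph{Circle homeomorphisms with weak discontinuities}, Adv. Soviet Math. 3 (1991), 57--98.

\bibitem[Kot84]{Kot84} S. Kotani, \emph{Ljapunov indices determine absolutely continuous spectra of stationary random one-dimensional Schr\"odinger operators}, in Stochastic analysis, North-Holland, 1984, 225--247.

\bibitem[Koz05]{Koz05} G. Kozma, \emph{Random homeomorphisms and Fourier expansions --- the pointwise behavior}, arXiv:math/0511036.

\bibitem[MM91]{MM91} M.-P. Malliavin and P. Malliavin, \emph{An infinitesimally quasi invariant measure on the group of diffeomorphisms of the circle}, in Special functions, Springer, 1991, 234--244.

\bibitem[Mat12]{Mat12} S. Matsumoto, \emph{Derivatives of rotation number of one parameter families of circle diffeomorphisms}, Kodai Math. J. 35 (2012), 115--125.

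\bibitem[MP15]{MP15} P. Mi{\l}o\'s and R. Peled, \emph{Delocalization of two-dimensional random surfaces with hard-core constraints}, Comm. Math. Phys. 340 (2015), 1--46.

\bibitem[P81]{P81} C.-E. Pfister, \emph{On the symmetry of the Gibbs states in two dimensional lattice systems}, Comm. Math. Phys. 79 (1981), 181--188.

\bibitem[R99]{R99} E. Risler, \emph{Lin\'earisation des perturbations holomorphes des rotations et applications}, M\'em. Soc. Math. Fr. 77 (1999).

\bibitem[Sh78]{Sh78} E. T. Shavgulidze, \emph{An example of a measure quasi-invariant with respect to the action of a group of diffeomorphisms of the circle}, Funct. Anal. Appl. 12 (1978), 203--207.

\bibitem[Sw88]{Sw88} G. \'Swi\k{a}tek, \emph{Rational rotation numbers for maps of the circle}, Comm. Math. Phys. 119 (1988), 109--128.

\bibitem[T14]{T14} M. Triestino, \emph{G\'en\'ericit\'e au sens probabiliste dans les diff\'eomorphismes du cercle}, arXiv:1411.5265.

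\bibitem[Ts92]{Ts92} M. Tsujii, \emph{Rotation number and one-parameter families of circle diffeomorphisms}, Ergodic Theory Dynam. Systems 12 (1992), 359--363.

\end{thebibliography}

\end{document}
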